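\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Amc}{\mathcal A}
\newcommand{\Dmc}{\mathcal D}
\newcommand{\Kmc}{\mathcal K}
\newcommand{\Smc}{\mathcal S}
\newcommand{\Tmc}{\mathcal T}
\newcommand{\Umc}{\mathcal U}
\newcommand{\Xmc}{\mathcal X}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hit}{Hit}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\id}{id}
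\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Opers with holonomy in the $\PGL(V)$-Hitchin component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The projective structures with Fuchsian holonomy on a closed surface $S$ are described by theorems of Faltings, Goldman and Tanigawa. We study their analogues in every rank, the opers with holonomy in the Hitchin component $\Hit_V(S)$. We prove a positivity property of the Goldman symplectic form, which implies that the opers on any Riemann surface meet the real representations transversely. In particular, the $\PGL_n$-opers with real holonomy are discrete, as predicted by the analytic Langlands correspondence. We then show that the opers with real holonomy form a disjoint union of copies of Teichm\"uller space, on each of which the Goldman form is K\"ahler. Finally, we prove Weyl laws for the opers with real holonomy and with Hitchin holonomy on a fixed Riemann surface. The latter make up a proportion $2^{-\dim\Hit_V(S)}$ of the former.
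\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a closed, connected, oriented surface $S$ of genus $g\geq2$ with fundamental group $\Gamma$, and a real vector space $V$ of dimension $n\geq 2$. The holonomies of hyperbolic metrics realize the Teichm\"uller space $\Tmc(S)$ as a component of the character variety of $\Gamma$ in $\PGL(2,\R)$. Hitchin \cite{Hi} found a similar component $\Hit_V(S)$ for the group $\PGL(V)$. It is a cell of dimension $2d$, where
\[d:=(n^2-1)(g-1),\]
and Labourie \cite{La} proved that it consists of discrete and faithful representations.

The Hitchin component carries Goldman's symplectic form $\omega$ \cite{Go84}, and one would like to know how much of the symplectic geometry of $\Tmc(S)$ extends to it. Sun, Wienhard and Zhang \cite{SWZ} generalized the twist flows, and Sun and Zhang \cite{SZ} showed that these flows give global Darboux coordinates, as in Wolpert's theorem. When $n=3$, Kim and Wan \cite{KW} recently showed that $\omega$ is the K\"ahler form of a mapping class group invariant metric.

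On $\Tmc(S)$, the twist flows can also be run in imaginary time. This is grafting, and at time $2\pi i$ it produces complex projective structures whose holonomy is again Fuchsian. These structures are well understood.
\begin{itemize}
\item Faltings \cite{Fa} proved that the projective structures on a fixed Riemann surface meet the real representations transversely.
\item Goldman \cite{Go87} proved that every projective structure with Fuchsian holonomy is a grafting along a multicurve. Tanigawa \cite{Ta} proved that each multicurve occurs exactly once on each Riemann surface. Hence these structures form a disjoint union of copies of $\Tmc(S)$.
\item Dumas \cite{Du} located them asymptotically in the space of quadratic differentials, where they are distributed like a lattice.
\end{itemize}

In higher rank, projective structures are replaced by \emph{opers} \cite{BD}, which are holomorphic differential operators of order $n$. Opers with real holonomy have attracted attention for a second reason. According to conjectures of Teschner \cite{Te} and of Etingof, Frenkel and Kazhdan \cite{EFK}, they form the spectrum of the quantum Hitchin system, and in particular they should be discrete (see also \cite{GW}). For $n\geq3$, the closest result that we know of is due to Wakabayashi \cite{Wak}, and concerns the opers induced from real projective structures. The classification for $n=2$ rests on the multicurve along which the developing map meets $\R\mathbb P^1$, which has no evident counterpart in higher rank.

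In this article, we prove analogues of the three statements above for every $n$.

\subsection{Statement of results}
For $X\in\Tmc(S)$, let $\Op(X)$ be the space of opers on $X$, see Section~\ref{sec:opers}. It is a complex affine space of dimension $d$, and these spaces form a holomorphic bundle $\Op(S)\to\Tmc(S)$. There is a holonomy map $\hol:\Op(S)\to\Xmc$ to the smooth part of the $\PGL(V\otimes\C)$-character variety. Let $\Xmc_\R\subset\Xmc$ be the fixed set of complex conjugation. We call an oper \emph{real} if its holonomy lies in $\Xmc_\R$, and \emph{Hitchin} if its holonomy lies in $\Hit_V(S)\subset\Xmc_\R$.

Our first result is a positivity property of the Goldman form.

\begin{thm}[Theorem \ref{thm:positive}]\label{thm:A}
Let $P\in\Op(X)$ be real. Then $i\,\omega(v,\bar v)>0$ for every non-zero vector $v$ tangent to $\hol(\Op(X))$ at $\hol(P)$. Hence $\hol|_{\Op(X)}$ is transverse to $\Xmc_\R$, and the real opers form a closed discrete subset of $\Op(X)$. Moreover, the holonomy of every real oper is conjugate into $\PGL(V)$.
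\end{thm}

Thus a real oper deforms uniquely when $X$ is perturbed. Our second result says that it never escapes to infinity.

\begin{thm}[Theorem \ref{thm:sheets}]\label{thm:B}
The set of real opers in $\Op(S)$ is a real-analytic submanifold, and each of its components projects diffeomorphically onto $\Tmc(S)$. The Hitchin opers form a union of these components. If $s:\Tmc(S)\to\Op(S)$ parameterizes a component, then $(\hol\circ s)^*\omega$ is a K\"ahler form on $\Tmc(S)$.
\end{thm}

Our third result counts real opers and Hitchin opers. Let $K$ be the canonical bundle of $X$, and write the opers on $X$ as $P_q$, with $q$ in
\[B_0:=\bigoplus_{k=2}^nH^0(X,K^k).\]
For $t>0$, set $t\cdot q:=(t^kq_k)_k$. The periods of spectral curves define a measure $\nu$ on $B_0$ with the same null sets as Lebesgue measure, see Section~\ref{sec:spectral}.

\begin{thm}[Theorem \ref{thm:count}]\label{thm:C}
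Let $\Omega\subset B_0$ be a bounded set whose boundary has measure zero. Then $\nu(\Omega)<\infty$, and
\begin{align*}
\lim_{t\to\infty}t^{-2d}\,\#\{q\in t\cdot\Omega:P_q\text{ is real}\}&=\pi^{-2d}\,\nu(\Omega),\\
\lim_{t\to\infty}t^{-2d}\,\#\{q\in t\cdot\Omega:P_q\text{ is Hitchin}\}&=(2\pi)^{-2d}\,\nu(\Omega).
\end{align*}
\end{thm}

When $n=2$, the ratio $2^{-2d}$ is the proportion of multicurves all of whose weights are even. When $n\geq3$, almost none of the opers counted here come from projective structures.

\begin{cor}[Corollary \ref{cor:dense}]
If $n\geq3$, then every $X\in\Tmc(S)$ carries infinitely many opers whose holonomy is a Zariski dense Hitchin representation.
\end{cor}

\begin{remark}
By Theorem \ref{thm:B}, the Hitchin opers on $X$ form a set that does not depend on $X$, and on which the mapping class group acts. It is natural to expect that this is the set of integral higher laminations of Fock and Goncharov \cite{FG}. We do not prove such a combinatorial description.
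\end{remark}

\subsection{Proof strategy}
An oper $P$ is holomorphic and its adjoint $P^*$ is antiholomorphic, so they commute. Thus $P$ behaves like a normal operator, and after a twist, it is real exactly when it annihilates a non-zero smooth density $\beta$. If $v$ is the variation of holonomy given by a lower order operator $A$, then $i\,\omega(v,\bar v)=2\|A\beta\|^2$. This gives Theorem \ref{thm:A}. For $n=2$, it is Faltings' argument.

To prove Theorem \ref{thm:B}, we complexify the condition of being real. Normality shows that the complexified equation has only real solutions over real parameters. A WKB argument, in the spirit of \cite{KNPS}, shows that its large solutions are almost real over nearby parameters. The maximum principle then bounds the speed of the real solutions, much as for the roots of hyperbolic polynomials \cite{Br}.

To prove Theorem \ref{thm:C}, we show that the real opers with smooth spectral curve are given by Bohr--Sommerfeld conditions, as expected in physics \cite{Te,GW}. The others are negligible because of an orthogonality relation, modeled on multiparameter spectral theory \cite{At} and separation of variables \cite{Sk}. Finally, we use Mochizuki's estimates \cite{Mo} to read off the Higgs bundle of a real oper from its Bohr--Sommerfeld integers modulo $2$.

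Section \ref{sec:background} collects background material, and Section \ref{sec:positive} proves Theorem \ref{thm:A}. Section \ref{sec:asymptotics} contains the asymptotic analysis, which Section \ref{sec:sheets} uses to prove Theorem \ref{thm:B}. Theorem \ref{thm:C} is proved in Sections \ref{sec:BS} and \ref{sec:Hitchin}.

\section{Opers, spectral curves, and Hitchin representations}\label{sec:background}

In this section we fix notation and recall standard facts. For opers we refer to \cite{BD,We}, and for spectral curves and Higgs bundles to \cite{BNR,Hi,Sch}. Set $N:=d+g=n^2(g-1)+1$. Fix a spin structure on $S$, which gives a square root of $K$ for every $X\in\Tmc(S)$.

\subsection{Opers and their holonomy}\label{sec:opers}

\begin{definition}
A \emph{linear oper} on $X$ is a holomorphic differential operator $P:K^{(1-n)/2}\to K^{(1+n)/2}$ that is locally of the form $\partial_z^n+a_1\partial_z^{n-1}+\dots+a_n$. It is an \emph{oper} if the one-form $a_1dz$ vanishes.
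\end{definition}

Let $\Amc$ be the space of holomorphic operators of order at most $n-1$ between these two bundles, and let $B:=H^0(X,K)\oplus B_0$. Choose an oper $P_0$, and a linear isomorphism $q\mapsto A_q$ from $B$ to $\Amc$ that sends $q_k\in H^0(X,K^k)$ to an operator of order $n-k$ with leading coefficient $q_k$. Then $P_q:=P_0+A_q$ runs over the linear opers, and is an oper exactly when $q\in B_0$. Locally over $\Tmc(S)$, these choices can be made holomorphically in $X$. For $p\in B$ and $h>0$, set
\[P(p,h):=h^nP_{h^{-1}\cdot p}.\]
Locally, $P(p,h)=(h\partial_z)^n+\sum_k(p_k+O(h))(h\partial_z)^{n-k}$.

The solutions of a linear oper $P$ form an irreducible local system $\Smc_P$ of rank $n$. The underlying holomorphic bundle is a jet bundle, whose Harder--Narasimhan quotients are $K^{(n-1)/2},\dots,K^{(1-n)/2}$. In particular,
\begin{equation}\label{eqn:notwist}
\text{if $L$ is a unitary character and $\Smc_P\otimes L\cong\Smc_P$, then $L$ is trivial.}
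\end{equation}

Let $\Xmc$ be the space of conjugacy classes of irreducible representations $\Gamma\to\PGL(V\otimes\C)$ with trivial centralizer. It is a complex manifold of dimension $2d$. The subset $\Xmc_\R$ is a real-analytic submanifold of real dimension $2d$, and $\Hit_V(S)$ is one of its components. The projectivized monodromy of $\Smc_P$ defines the holomorphic map $\hol:\Op(S)\to\Xmc$, which is injective on each $\Op(X)$. Sanders \cite{San} proved that $\hol$ is an immersion.

We say that a linear oper $P$ is \emph{self-conjugate} if $\Smc_P\cong\overline{\Smc_P}$. For $\eta\in H^0(X,K)$, let $P^\eta:=e^{\int\eta}\circ P\circ e^{-\int\eta}$. Every linear oper is uniquely of the form $P^\eta$ with $P\in\Op(X)$.

\begin{lem}\label{lem:twist}
An oper $P$ is real if and only if $P^\eta$ is self-conjugate for some $\eta$. In that case, these $\eta$ form a coset of the lattice $\{\eta:[\im\eta]\in\pi H^1(X,\Z)\}$.
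\end{lem}

\begin{proof}
The oper $P$ is real if and only if $\Smc_P\otimes L\cong\overline{\Smc_P}$ for some character $L$. Since $\det\Smc_P$ is trivial, so is $L^n$, and hence $L$ is unique by \eqref{eqn:notwist}. On the other hand, $P^\eta$ is self-conjugate if and only if we can take $L=\exp(2i\oint\im\eta)$. The lemma follows because $\eta\mapsto[\im\eta]$ is an isomorphism onto $H^1(X,\R)$.
\end{proof}

\subsection{The Goldman symplectic form}\label{sec:Goldman}
An infinitesimal deformation of a flat bundle $\Smc$ is the class of a closed one-form with values in $\End\Smc$, and the Goldman form is
\[\omega([a],[a'])=\int_S\tr(a\wedge a').\]
The traceless classes form the tangent space to $\Xmc$. On $\Hit_V(S)$, this is the de Rham version of the cup product used in \cite{SZ}.

Let $\psi_1,\dots,\psi_n$ be a local basis of $\Smc_P$, and let $\chi_1,\dots,\chi_n$ be the last column of the inverse of its Wronskian matrix. The $\chi_i$ form the dual basis of solutions of the transposed operator $P^T:K^{(1-n)/2}\to K^{(1+n)/2}$. Set
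\[e(z):=\sum_i\chi_i(z)\,\psi_i\in\Smc_P.\]
By variation of constants, the deformation of $\Smc_P$ given by $A\in\Amc$ is the class of the holomorphic one-form
\begin{equation}\label{eqn:class}
a_A:\psi\mapsto(A\psi)(z)\,e(z)\,dz.
\end{equation}
In particular, $\omega([a_A],[a_{A'}])=0$ for all $A,A'\in\Amc$.

\subsection{Spectral curves and the period measure}\label{sec:spectral}
For $p\in B$, the \emph{spectral curve} $\Sigma_p$ is the zero set of $\lambda^n+p_1\lambda^{n-1}+\dots+p_n$ in the total space of $K$, where $\lambda$ is the tautological one-form. We call its local branches the \emph{roots} of $p$, and write $\varpi:\Sigma_p\to X$ for the projection. The curve $\Sigma_p$ is smooth when $p$ lies outside a proper algebraic subset $\Dmc\subset B$.

Let $p\notin\Dmc$. Since $\varpi_*\mathcal O=\mathcal O\oplus K^{-1}\oplus\dots\oplus K^{1-n}$, the curve $\Sigma_p$ is connected of genus $N$, and $\varpi^*$ is injective on Jacobians. The variation of $\lambda$ identifies $T_pB$ with the holomorphic one-forms on $\Sigma_p$. Thus, if $c_1,\dots,c_{2N}$ is a basis of $H_1(\Sigma_p,\Z)$, then the functions $\im\oint_{c_i}\lambda$ are real coordinates on $B$ near $p$. Let $\widehat\nu$ be Lebesgue measure in these coordinates, extended by zero over $\Dmc$.

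In the same way, $T_pB_0\cong H^1(\Sigma_p,\R)/\varpi^*H^1(X,\R)$ for $p\in B_0\setminus\Dmc$. Let $\nu$ be the measure on $B_0$ that gives covolume one to the lattice $H^1(\Sigma_p,\Z)/\varpi^*H^1(X,\Z)$, again extended by zero. Translating spectral curves by one-forms identifies $B_0\times H^0(X,K)$ with $B$, and under this identification,
\begin{equation}\label{eqn:product}
\widehat\nu=\nu\times\nu_1,
\end{equation}
where $\nu_1$ is the Lebesgue measure that gives covolume one to $\{\eta:[\im\eta]\in H^1(X,\Z)\}$.

\subsection{Higgs bundles of real representations}\label{sec:Higgs}
An irreducible flat bundle on $X$ has a harmonic metric. Its connection then splits as $D=\nabla+\phi+\phi^\dagger$, where $\nabla$ is unitary and $\phi$ is a Higgs field on the holomorphic bundle $E$ defined by $\nabla$. If the monodromy lies in $\GL(V)$, then $E$ has a non-degenerate $\nabla$-parallel symmetric bilinear form $Q$, for which $\phi$ is symmetric.

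Suppose in addition that the spectral curve $\Sigma$ of $\phi$ is smooth. Then $E=\varpi_*M$, where $M$ is a square root of $K_\Sigma\otimes\varpi^*K^{-1}$. Away from the branch points, each eigenline of $\phi$ contains two vectors $\pm u$ with $Q(u,u)=1$. Following them around a loop $c$ in $\Sigma$ gives a sign $\epsilon(c)$. Tensoring $M$ with an element of $H^1(\Sigma,\{\pm1\})$ multiplies $\epsilon$ by that element. Hence, given $\Sigma$, the Higgs bundle is determined by its \emph{sign vector}
\[(\epsilon(c_1),\dots,\epsilon(c_{2N}))\in\{\pm1\}^{2N}.\]

The monodromy is projectively Hitchin if and only if $(E,\phi)$ is obtained from a point of Hitchin's section by adding a scalar one-form to $\phi$ and tensoring $E$ with an element of $H^1(X,\{\pm1\})$. Since $\varpi^*$ is injective, this happens for exactly $2^{2g}$ sign vectors. We call them the \emph{Hitchin sign vectors}. They are locally constant as $\Sigma$ varies.

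\section{The Goldman form is positive on opers}\label{sec:positive}

The goal of this section is to prove Theorem \ref{thm:A}. We first characterize the self-conjugate linear opers by the existence of a kernel, and then use the kernel to compute $\omega$.

\subsection{Opers as normal operators}
For each pair of signs, let
\[E_{\pm\pm}:=K^{(1\pm n)/2}\otimes\overline K^{(1\pm n)/2}.\]
A holomorphic differential operator $A:K^{(1-n)/2}\to K^{(1+n)/2}$ acts on smooth sections through the first factor, and changes the first sign from $-$ to $+$. The antiholomorphic operator $A^*:=\overline{A^T}$ acts in the same way through the second factor. Holomorphic operators commute with antiholomorphic ones. The bundles $E_{+-}$ and $E_{-+}$ have the intrinsic inner product $\langle f,f'\rangle=\int_Xf\overline{f'}\,dx\,dy$.

\begin{lem}\label{lem:normal}
If $A,A'$ are holomorphic operators as above and $b,b'$ are sections of $E_{--}$, then $\langle Ab,A'b'\rangle=\langle A'^*b,A^*b'\rangle$. In particular, $\|Ab\|=\|A^*b\|$.
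\end{lem}

\begin{proof}
After integrating by parts, the two sides are $\int(A'^*Ab)\,\overline{b'}$ and $\int(AA'^*b)\,\overline{b'}$.
\end{proof}

Let $P$ and $P'$ be linear opers, and let $\psi_i$ and $\chi_i$ be dual bases of solutions of $P'$ and $P'^T$. The local solutions of the system $P\beta=P'^*\beta=0$ are the sums of products of a solution of $P$ with some $\overline{\chi_i}$. Thus its global solutions in $E_{--}$ are the sections
\begin{equation}\label{eqn:beta}
\beta=\sum_i\sigma(\psi_i)\,\overline{\chi_i},
\end{equation}
where $\sigma:\Smc_{P'}\to\Smc_P$ is an antilinear map of local systems. If $\beta\neq0$, then $\sigma$ is bijective by irreducibility. In that case,
\begin{equation}\label{eqn:injective}
A\beta\neq0\quad\text{for every non-zero }A\in\Amc,
\end{equation}
because otherwise an operator of order less than $n$ would have the $n$ independent solutions $\sigma(\psi_i)$.

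\begin{prop}\label{prop:kernel}
Let $P$ and $P'$ be linear opers on $X$.
\begin{enumerate}
\item If $\Smc_P\cong\overline{\Smc_{P'}}$, then $P=P'$.
\item $P$ is self-conjugate if and only if $P\beta=0$ for some non-zero section $\beta$ of $E_{--}$. In that case $P^*\beta=0$, and $\beta$ is unique up to scale.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take $\beta\neq0$ with $P\beta=P'^*\beta=0$. Lemma \ref{lem:normal} gives $P'\beta=0$, so $(P-P')\beta=0$. Now apply \eqref{eqn:injective}.

(2) By Lemma \ref{lem:normal}, $P\beta=0$ if and only if $P^*\beta=0$. Now apply \eqref{eqn:beta} and Schur's lemma.
\end{proof}

\subsection{A formula for the Goldman form}
Let $P$ be self-conjugate, and let $\sigma$ be an antilinear automorphism of $\Smc_P$. After scaling, $\sigma^2=\varepsilon\in\{\pm1\}$. Complex conjugation acts on forms with values in $\End\Smc_P$ by $\bar a:=\sigma a\sigma^{-1}$. Let $\beta$ be given by \eqref{eqn:beta}.

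\begin{thm}\label{thm:positive}
We have $\varepsilon=1$, and for all $A,A'\in\Amc$,
\[i\,\omega\big([a_A],[\overline{a_{A'}}]\big)=2\langle A\beta,A'\beta\rangle.\]
Consequently, the classes $[a_A]$ form a subspace $T$ with $H^1(X,\End\Smc_P)=T\oplus\overline T$, and Theorem \ref{thm:A} holds.
\end{thm}

\begin{proof}
By \eqref{eqn:class}, $a_A$ has rank one, and
\[\overline{a_{A'}}:\psi\mapsto\overline{(A'\sigma^{-1}\psi)(z)}\;\sigma e(z)\,d\bar z.\]
Applying $A$ to the solution $\sigma e(z)=\sum_i\overline{\chi_i(z)}\,\sigma(\psi_i)$ and evaluating at $z$ gives $(A\beta)(z)$. Since $\sigma^{-1}=\varepsilon\sigma$, we obtain
\[\tr(a_A\wedge\overline{a_{A'}})=\varepsilon\,A\beta\cdot\overline{A'\beta}\;dz\wedge d\bar z.\]
This proves the formula up to the factor $\varepsilon$. Now let $A$ be the derivative of $s\mapsto P^{s\eta}$ at $s=0$, where $\eta\neq0$. Then $[a_A]=\pm[\eta\cdot\id]$, so
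\[2\varepsilon\|A\beta\|^2=n\,i\int_X\eta\wedge\bar\eta>0.\]
Hence $\varepsilon=1$, which means that the monodromy of $\Smc_P$ is conjugate into $\GL(V)$.

By \eqref{eqn:injective}, $\dim T=N$ and $i\,\omega(v,\bar v)>0$ for all non-zero $v\in T$. Since $T$ is isotropic, it follows that $T\cap\overline T=0$. The decomposition holds because $H^1(X,\End\Smc_P)$ has dimension $2N$.

Finally, a real oper has a self-conjugate twist by Lemma \ref{lem:twist}, and twisting does not change the projectivized monodromy. Restricting to the operators $A$ of order at most $n-2$ gives the positivity in Theorem \ref{thm:A}. In particular, no non-zero tangent vector to $\Op(X)$ is sent to a tangent vector to $\Xmc_\R$. The two manifolds have complementary dimensions, so they are transverse.
\end{proof}

\section{Asymptotics of flat bundles}\label{sec:asymptotics}

In this section we show that a diverging sequence of flat bundles has at most one limiting spectral curve over $X$. We then show that this curve can be computed either from an oper or from a harmonic metric. Throughout, $t=t_j$ is a sequence tending to infinity. We suppress the index $j$, and call a quantity \emph{exponentially small} if it is $O(e^{-ct})$ for some $c>0$.

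\subsection{Norms of a given type}
For $p\in B$, let $\Delta_p\subset X$ be the finite set where the number of distinct roots of $p$ is not maximal.

\begin{definition}\label{def:type}
Consider a sequence of flat bundles of rank $n$ on $S$ with continuous Hermitian norms. The norms have \emph{type $p$} if the following hold.
\begin{enumerate}
\item Parallel transport along any path of length $\ell\leq1$ has norm at most $e^{Ct\ell+o(t)}$.
\item Every point outside $\Delta_p$ has a neighborhood $U$ with flat frames $e_1,\dots,e_n$ such that, uniformly in $z\in U$ and $x\in\C^n$,
\[\Big|\sum_ix_ie_i\Big|(z)=e^{o(t)}\max_i|x_i|e^{tf_i(z)}.\]
Here $f_i=\re\int\lambda_i$, and $\lambda_1,\dots,\lambda_n$ are the roots of $p$ with multiplicity.
\end{enumerate}
We refer to $U$, together with these frames, as a \emph{chart}.
\end{definition}

Suppose that $p\notin\Dmc$, and let $c$ be a loop in $\Sigma_p\setminus\varpi^{-1}(\Delta_p)$. Cover its projection by a chain of charts $U_0,\dots,U_r=U_0$. In each chart, $c$ singles out a root, and hence a frame vector. Expand this vector of $U_a$ in the frame of $U_{a+1}$, and take the coefficient of the vector singled out there. The product of these $r$ coefficients is the \emph{multiplier} $m(c)$.

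\begin{prop}\label{prop:compare}
Suppose that one sequence of flat bundles has norms of type $p$ and norms of type $p'$.
\begin{enumerate}
\item Then $p=p'$.
\item Let $p\notin\Dmc$, and let $m(c)$ and $m'(c)$ be multipliers for the two norms, computed with the same chain of open sets. Then $m(c)/m'(c)\to1$.
\end{enumerate}
\end{prop}

\begin{proof}
We pass to subsequences freely. Let $e^{tw_k(z)}$ be the operator norm at $z$ of the identity map of the $k$-th exterior power, from the first norm to the second. Fix $z_0\in X$. By Definition \ref{def:type}(1), $w_k-w_k(z_0)$ converges uniformly to a Lipschitz function $u_k$.

On a set $U$ that is a chart for both norms, write $e_i=\sum_lC_{li}e'_l$, and consider the normalized matrix
\[M_{li}(z):=C_{li}\,e^{t(f'_l(z)-f_i(z))}.\]
Up to $o(1)$, $w_k$ is the maximum of $t^{-1}\log|M_{LI}|$ over the $k\times k$ minors $M_{LI}$. Each of these functions is a constant plus the harmonic function $\sum_{l\in L}f'_l-\sum_{i\in I}f_i$. Thus $u_k$ is subharmonic outside a finite set. Being continuous, it is subharmonic on $X$, so $u_k=0$.

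(1) Fix $z\in U$ and apply Gaussian elimination with complete pivoting to $M(z)$. This orders the rows as $l_1,\dots,l_n$ and the columns as $i_1,\dots,i_n$, so that each leading minor is comparable to the largest minor of its size, with constants depending only on $n$. We may assume that the orderings do not depend on $j$. Since $u_k=0$, the harmonic function $\sum_{a\leq k}(f'_{l_a}-f_{i_a})$ has a maximum at $z$, and so is constant. This holds for all $k$, so $\lambda'_{l_k}=\lambda_{i_k}$. Hence $p=p'$.

(2) Relabel the frames and rescale them by positive constants, so that $f'_i=f_i$. Also rescale the second norm and its frames so that $w_1(z_0)=0$. This does not affect the multipliers. Then the largest entry of $M$ has modulus $e^{o(t)}$ throughout $U$. If $l\neq i$, then $f_l-f_i$ has no interior maximum, so $M_{li}$ is exponentially small on compact subsets of $U$. The diagonal entries $M_{ii}=C_{ii}$ are constant.

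The same reasoning applies to the transition matrix between two overlapping charts of one norm, and to its inverse. So after normalization, such a matrix has exponentially small entries off the diagonal, and all of its diagonal entries have modulus $e^{o(t)}$.

Let $T$ and $T'$ be the transition matrices from $U$ to an overlapping set $\widetilde U$ for the two norms. Then $\widetilde CT=T'C$. If $|C_{ii}|=e^{o(t)}$, the $i$-th diagonal entry of this identity reads
\[\widetilde C_{ii}T_{ii}=T'_{ii}C_{ii}\,(1+o(1)),\]
and it follows that $|\widetilde C_{ii}|=e^{o(t)}$. Some diagonal entry of $C$ has modulus $e^{o(t)}$, and $\Sigma_p\setminus\varpi^{-1}(\Delta_p)$ is connected. So the displayed identity holds for every root and every pair of overlapping charts. Multiplying these identities along $c$ proves (2).
\end{proof}

\subsection{The type of a sequence of opers}\label{sec:WKB}
Let $p\notin\Dmc$, and let $\lambda$ be a root of $p$ away from $\Delta_p$. The equation $P(p,h)\psi=0$ has a formal solution
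\begin{equation}\label{eqn:formal}
\psi=e^{h^{-1}\int\lambda}(b_0+hb_1+\cdots),\qquad b_0\neq0,
\end{equation}
which is unique up to a factor independent of $z$. Continuation along a loop $c$ in $\Sigma_p\setminus\varpi^{-1}(\Delta_p)$ multiplies $\psi$ by $\exp(\Pi_c/h)$, where
\[\Pi_c(p,h)=\oint_c\lambda+O(h)\]
is a formal power series in $h$. Using Borel's lemma, we realize $\Pi_c$ locally in $p$ as a smooth function of $(p,h)$.

\begin{prop}\label{prop:opertype}
Let $w\mapsto X_w$ be a holomorphic family with $X_0=X$. Trivialize the bundles $H^0(X_w,K^k)$ holomorphically.
\begin{enumerate}
\item If $w_j\to0$ and $t_j^{-1}\cdot q_j\to p$, then the local systems of the linear opers $P_{q_j}$ on $X_{w_j}$ have norms of type $p$.
\item Suppose also that $w_j=0$ and $p\notin\Dmc$, and set $h:=1/t$. Then the charts can be chosen so that $m(c)=\exp\big(\Pi_c(h\cdot q,h)/h\big)(1+o(1))$.
\end{enumerate}
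\end{prop}

\begin{proof}
We use the classical method of block diagonalization \cite{Was}.

(1) In a local coordinate, let the norm of a solution $\psi$ be that of the vector $(\psi,h\psi',\dots,h^{n-1}\psi^{(n-1)})$, where $h=1/t$. A change of coordinate changes this norm by a bounded factor, so we may patch these norms with a partition of unity. Then Definition \ref{def:type}(1) follows from Gr\"onwall's inequality.

Near a point outside $\Delta_p$, any two roots $\lambda_i,\lambda_k$ are either identical or nowhere equal. Set $y_1:=\psi$ and $y_{i+1}:=\delta^{-1}(h\partial_z-\lambda_i)y_i$, where $\delta=\delta_j\geq h$ tends to zero slowly enough. This changes norms by a factor $e^{o(t)}$, and turns the equation into
\[hy'=(\Lambda+R)y,\qquad\Lambda:=\operatorname{diag}(\lambda_i),\]
where $R$ is holomorphic and tends to zero uniformly.

Let $U$ be a small square with generic side directions. Then whenever $\lambda_i\neq\lambda_k$, there is a vertex $z_{ik}$ such that $\re((\lambda_i-\lambda_k)v)\leq-c<0$ on $U$, for all unit vectors $v$ that point from $z_{ik}$ into $U$. Group the indices into blocks of equal roots. We look for a matrix $W$ with zero diagonal blocks such that $y=(\id+W)\tilde y$ transforms the system into $h\tilde y'=(\Lambda+F)\tilde y$, with $F$ block diagonal. This holds if $F$ is the block diagonal part of $R(\id+W)$ and
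\[W_{ik}(z)=\frac1h\int_{z_{ik}}^z\exp\Big(\frac1h\int_\zeta^z(\lambda_i-\lambda_k)\Big)\big(R(\id+W)-WF\big)_{ik}(\zeta)\,d\zeta.\]
On the segment from $z_{ik}$ to $z$, the exponential has modulus at most $e^{-c|z-\zeta|/h}$. So the right side is a contraction of a small ball of bounded holomorphic matrices, and there is a solution with $W=O(\sup|R|)$. On each block, $\Lambda$ is scalar and $F=o(1)$. Gr\"onwall's inequality now gives the frames in Definition \ref{def:type}(2).

(2) Here the roots are distinct, so we can instead diagonalize the leading term exactly, using the roots of $h\cdot q$. Then $R=O(h)$, $W=O(h)$, and $F$ agrees with the diagonal part of $R$ up to $O(h^2)$. Solving the same equations formally produces the solutions \eqref{eqn:formal}. Thus each frame vector agrees with the leading term of a formal solution up to a relative error $O(h)$, and the claim follows.
\end{proof}

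\subsection{The type of a sequence of harmonic metrics}
We use the following estimates for a harmonic bundle on a disk whose Higgs field has eigenvalues $O(t)$. They are due to Simpson \cite{Si} and Mochizuki \cite[Section 2]{Mo}, and hold on any smaller disk.
\begin{enumerate}
\item[(a)] $|\phi|=O(t)$.
\item[(b)] Suppose that the eigenvalues lie within $\delta t/100$ of finitely many constants, whose minimal mutual distance is $\delta t$, with $\delta>0$ fixed. Let $\pi_\alpha$ be the corresponding spectral projections. Then $\pi_\alpha-\pi_\alpha^\dagger$ is exponentially small.
\end{enumerate}

\begin{prop}\label{prop:harmonictype}
Consider a sequence of harmonic bundles on $X$ such that the characteristic polynomial of $-2\phi/t$ converges to $p\in B$.
\begin{enumerate}
\item The harmonic metrics have type $p$.
\item If $p\notin\Dmc$ and the monodromies lie in $\GL(V)$, then the charts can be chosen so that $m(c)/|m(c)|-\epsilon(c)\to0$.
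\end{enumerate}
\end{prop}

\begin{proof}
(1) Definition \ref{def:type}(1) follows from (a). On a small disk outside $\Delta_p$, write $\phi=f\,dz$ and apply (b), with one projection $\pi_\alpha$ for each distinct root $\lambda_\alpha$ of $p$. Since $\pi_\alpha$ is holomorphic and commutes with $f$, we have
\[[f^\dagger,\pi_\alpha]=[f^\dagger,\pi_\alpha-\pi_\alpha^\dagger],\qquad\nabla_z\pi_\alpha=\nabla_z(\pi_\alpha-\pi_\alpha^\dagger).\]
By Hitchin's equation, $\nabla_{\bar z}\nabla_z\pi_\alpha=\pm[f,[f^\dagger,\pi_\alpha]]$, which is therefore exponentially small. Interior elliptic estimates on disks of radius $1/t$ now show that $D\pi_\alpha$ is exponentially small.

Next, we claim that $s:=(f+t\lambda_\alpha/2)\pi_\alpha$ is $o(t)$. It is holomorphic and commutes with $f$, so Hitchin's equation gives
\[\partial_z\partial_{\bar z}|s|^2=|\nabla_zs|^2+|[f^\dagger,s]|^2.\]
Integrating against a cutoff function and using (a), we get $\int|[f^\dagger,s]|^2=O(t^2)$ on a smaller disk. By (b), $[f^\dagger,s]-[s^\dagger,s]$ is exponentially small. So $s/t$ is bounded, its eigenvalues tend to zero, and its commutator with its adjoint tends to zero in $L^2$. Hence $s/t\to0$ in $L^2$. Since $|s|^2$ is subharmonic, the convergence is locally uniform, which proves the claim.

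Thus, up to an error $O(e^{-ct})$, $D$ is the orthogonal direct sum of the connections $\pi_\alpha D\pi_\alpha$. The $\alpha$-th summand differs from a unitary connection by $-t\re\lambda_\alpha+o(t)$. Choose orthonormal bases of the summands at the center of the disk, and extend them to flat sections. On a disk of radius much smaller than $c$, the error remains exponentially small after radial integration. So these frames satisfy Definition \ref{def:type}(2).

(2) Now the summands are the eigenlines of $\phi$. Let $\phi_i$ be the eigenvalues, and let $u_i$ be eigenvectors with $Q(u_i,u_i)=1$. The eigenlines are $Q$-orthogonal and $Q$ is $\nabla$-parallel, so $\pi_i\nabla u_i=0$. Hence we may take each $e_i$ to be a positive multiple of $\exp(-2\re\int\phi_i)\,u_i$, up to an exponentially small relative error. Up to positive factors and factors $1+o(1)$, the coefficients that define $m(c)$ are then the signs relating the choices of $u_i$ in consecutive charts. Their product is $\epsilon(c)$.
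\end{proof}

\section{Real opers extend over Teichm\"uller space}\label{sec:sheets}

In this section we prove Theorem \ref{thm:B}. The main step is the following a priori bound.

\begin{prop}\label{prop:bounded}
Let $w\mapsto X_w$ be a holomorphic family as in Proposition \ref{prop:opertype}. There is a $\delta>0$ with the following property. If $I\subset[-\delta,\delta]$ is an interval, and $q:I\to\C^N$ is a continuous path such that $P_{q(w)}$ is self-conjugate on $X_w$ for all $w\in I$, then $q$ is bounded.
\end{prop}

\begin{proof}
Let $\Smc(w,q)$ be the local system of $P_q$ on $X_w$, and define
\[Z:=\big\{(w,q,r):\Smc(w,q)\cong\overline{\Smc(\bar w,\bar r)}\big\}.\]
The traces of both local systems are holomorphic in $(w,q,r)$, so $Z$ is a closed analytic set. Over a real $w$, Proposition \ref{prop:kernel}(1) shows that every point of $Z$ has $r=\bar q$. Near such a point, $Z$ is the graph of a holomorphic function of $w$, by the decomposition in Theorem \ref{thm:positive} and the implicit function theorem.

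Let $\tau:=\max_k\max(|q_k|,|r_k|)^{1/k}$. Using the standard bilinear form in each of the chosen trivializations, define the holomorphic function
\[F:=\sum_{k=1}^n(q_k\cdot r_k)^{n!/k}.\]
Consider a sequence in $Z$ with $w\to0$ and $\tau\to\infty$, such that $\tau^{-1}\cdot q\to p$ and $\tau^{-1}\cdot r\to p'$. By Proposition \ref{prop:opertype}(1), the local systems have norms of type $p$ and norms of type $\overline{p'}$. So $p'=\bar p\neq0$ by Proposition \ref{prop:compare}(1), and $F/\tau^{2\cdot n!}$ has a positive limit. It follows that there are positive constants $\delta,c,C$ such that
\[\re(F+C)\geq1+c\,\tau^{2\cdot n!}\quad\text{on }Z\cap\{|w|<3\delta\}.\]
On this set, let $G:=\log(F+C)$. Then $|\im G|<\pi/2$, while $\re G$ is non-negative and tends to infinity with $\tau$. Also, $\im G=0$ wherever $w$ is real.

Fix $w_0\in I$. Let $Y$ be the normalization of the irreducible component of $Z\cap\{|w|<3\delta\}$ through $(w_0,q(w_0),\overline{q(w_0)})$. It is a connected Riemann surface. Consider the half disk $\{|w-w_0|\leq\delta,\ \im w\geq0\}$. The harmonic function
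\[H(w):=\frac\pi2\left(\frac{2\im w}{\delta}+\frac{\re\,(w-w_0)^2}{\delta^2}\right)\]
is non-negative on its diameter, and is at least $\pi/2$ on its arc. For $\kappa>0$ and either sign, the function
\[\pm\im G-H-\kappa\re G\]
is harmonic on $Y$. It attains a maximum on the part of $Y$ above the half disk, and it is non-positive above the boundary. If the maximum is attained above an interior point, then the function is constant on $Y$. In either case, it is non-positive above the whole half disk. Letting $\kappa\to0$ gives $|\im G|\leq H$ there.

Now view $G$ as a function of $w$ on the branch through our point. Then $\im G(w_0+iy)=yG'(w_0)+O(y^2)$, so $|G'(w_0)|\leq\pi/\delta$. Since $w_0\in I$ was arbitrary, $G$ is bounded along the path, and hence so is $\tau$.
\end{proof}

\begin{thm}\label{thm:sheets}
The real opers form a real-analytic submanifold of $\Op(S)$, whose projection to $\Tmc(S)$ is a trivial covering. For every section $s$ of this covering, $(\hol\circ s)^*\omega$ is a K\"ahler form, and either all or none of the opers $s(X)$ are Hitchin.
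\end{thm}

\begin{proof}
By Theorem \ref{thm:A}, the real opers form a closed real-analytic submanifold, and its projection to $\Tmc(S)$ is a local diffeomorphism. Realize $\Tmc(S)$ as a domain in $\C^{3g-3}$. We claim that every straight segment lifts, starting from any point above its origin.

Suppose that a lift is defined up to, but not including, some point of the segment. The character $L$ in the proof of Lemma \ref{lem:twist} is unique and lies in a finite set, so it is constant along the lift. Hence we can twist the lift continuously into a path of self-conjugate linear opers. By Proposition \ref{prop:bounded}, this path is bounded. So the lift accumulates at a real oper above the missing point, and therefore extends past it. This proves the claim.

Lifting the radii of a ball now shows that every ball in $\Tmc(S)$ is evenly covered. The covering is trivial because $\Tmc(S)$ is simply connected. The last statement holds because $\Hit_V(S)$ is a component of $\Xmc_\R$.

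It remains to prove that $\omega':=(\hol\circ s)^*\omega$ is K\"ahler. Let $T$ be the tangent space to $\hol(\Op(X))$ at $\hol(s(X))$. For $\mu\in T_X\Tmc(S)$, write $d(\hol\circ s)(\mu)=v+\bar v$ with $v\in T$. The map $\mu\mapsto\bar v$ is the map $T_X\Tmc(S)\to T\Xmc/T\cong\overline T$ induced by $d\hol$. It is complex linear and injective, because $\hol$ is a holomorphic immersion. Since $T$ and $\overline T$ are isotropic, $\omega'$ has type $(1,1)$. Finally, for $\mu\neq0$,
\[\omega'(\mu,i\mu)=\omega(v+\bar v,-iv+i\bar v)=2i\,\omega(v,\bar v)>0.\qedhere\]
\end{proof}

\section{Counting self-conjugate opers}\label{sec:BS}

For the rest of the paper, we fix $X$ and study the sets
\[\mathcal R_h:=\{p\in B:P(p,h)\text{ is a multiple of a self-conjugate linear oper}\}\]
as $h\to0$. In this section we describe $\mathcal R_h$ away from $\Dmc$, and show that few of its points lie near $\Dmc$. We use the basic semiclassical calculus, for which we refer to \cite{Zw}.

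Identify $T^*X$ with the total space of $K$, so that $h\partial_z$ has symbol $\lambda/dz$. Then $P(p,h)$ and its adjoint are elliptic away from $\Sigma_p$, including at fiber infinity. By Proposition \ref{prop:kernel}, $p\in\mathcal R_h$ if and only if $P(p,h)$ has a kernel on $E_{--}$. We give sections of $E_{--}$ a semiclassical Sobolev norm of order $n$, and sections of $E_{+-}$ their $L^2$ norm.

The index of $P(p,h)$ is that of a composition of $n$ operators of type $\partial$. Their conjugates are $\bar\partial$ operators on line bundles of degree $-k(2g-2)$, for $0\leq k<n$. So by the Riemann--Roch theorem,
\begin{equation}\label{eqn:index}
\operatorname{ind}P(p,h)=-\sum_{k=0}^{n-1}(2k+1)(g-1)=1-N.
\end{equation}

\subsection{Bohr--Sommerfeld conditions}\label{sec:regular}
Let $\Umc$ be a small ball whose closure avoids $\Dmc$. For $p\in\Umc$, choose continuously varying loops $c_1,\dots,c_{2N}$ in $\Sigma_p\setminus\varpi^{-1}(\Delta_p)$ that form a basis of $H_1(\Sigma_p,\Z)$. Define
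\[\Theta_h(p):=\big(\im\Pi_{c_i}(p,h)\big)_{i}\in\R^{2N}.\]
As $h\to0$, $\Theta_h$ converges smoothly to the period coordinates of Section \ref{sec:spectral}. So we may assume that the $\Theta_h$ are uniformly bi-Lipschitz diffeomorphisms onto their images. We call $p\in\Umc$ a \emph{Bohr--Sommerfeld point} with \emph{label} $\mathbf m\in\Z^{2N}$ if $\Theta_h(p)=\pi h\,\mathbf m$.

We need the following consequence of the microlocal normal form for commuting operators.

\begin{thm}[\cite{CdV,VN}]\label{thm:microlocal}
Let $Q_1,Q_2$ be commuting, formally self-adjoint, semiclassical differential operators on an open subset of $\R^2$. Suppose that their principal symbols vanish at a point $x$ of phase space, and have independent differentials there. Then the equations $Q_1u=Q_2u=O(h^\infty)$ have a microlocal solution near $x$ that is a Lagrangian distribution on the joint zero set, with elliptic classical symbol. Every $L^2$-bounded microlocal solution near $x$ is, modulo $O(h^\infty)$, a multiple of this one by a constant depending on $h$. These statements hold locally uniformly in smooth parameters.
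\end{thm}

For $v\in B$, set $A(v):=P(p+v,h)-P(p,h)$. This is linear in $v$ and independent of $p$.

\begin{lem}\label{lem:quasimode}
Let $p=p(h)$ stay in a compact subset of $\Umc$ along a sequence $h\to0$, and write $P:=P(p,h)$. Call a unit section $\beta$ of $E_{--}$ a \emph{quasimode} if $\|P\beta\|=O(h^\infty)$.
\begin{enumerate}
\item Any two quasimodes are proportional modulo $O(h^\infty)$.
\item If there is a quasimode, then $p$ is within $O(h^\infty)$ of a Bohr--Sommerfeld point.
\item If $p$ is a Bohr--Sommerfeld point, then there is a quasimode $\beta$, and $\|A(v)\beta\|\geq c|v|$ for all $v\in B$. The constants are uniform in $p$.
\end{enumerate}
\end{lem}

\begin{proof}
In a local coordinate, $P^*$ is the formal adjoint of $P$ and commutes with it. Since $\Sigma_p$ is smooth, Theorem \ref{thm:microlocal} applies to $(P+P^*)/2$ and $(P-P^*)/2i$ at every point of $\Sigma_p$, including the ramification points. So the microlocal solutions of $P\beta=P^*\beta=0$ form a local system of rank one on $\Sigma_p$, modulo $O(h^\infty)$.

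We compute its monodromy along $c_i$. Let $\psi$ be the formal solution \eqref{eqn:formal}, and let $\chi$ be the formal solution of $P^T\chi=0$ with phase $-\int\lambda$. Then $\psi\overline\chi$ has the oscillatory factor $\exp(2ih^{-1}\im\int\lambda)$, and it generates the microlocal solutions along $c_i$. The Lagrange pairing of $\psi$ and $\chi$ is independent of $z$, and it is non-zero because $\lambda$ is a simple root. So continuation along $c_i$ multiplies $\chi$ by $\exp(-\Pi_{c_i}/h)$. Hence the monodromy is $\exp(2ih^{-1}\im\Pi_{c_i})$.

A quasimode also satisfies $\|P^*\beta\|=O(h^\infty)$ by Lemma \ref{lem:normal}, and by ellipticity it is $O(h^\infty)$ microlocally away from $\Sigma_p$. So it is a global section of the local system, of size comparable to one. Since $\Sigma_p$ is connected, (1) and (2) follow.

At a Bohr--Sommerfeld point, the monodromy is trivial. So a microlocal partition of unity glues the local solutions into a quasimode $\beta$, which is a Lagrangian distribution with elliptic symbol. Applying $A(v)$ multiplies this symbol by the restriction of $\sum_kv_k\lambda^{n-k}$ to $\Sigma_p$. This restriction is not identically zero when $v\neq0$, because $\Sigma_p$ has $n$ sheets. This proves (3).
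\end{proof}

\begin{prop}\label{prop:BS}
Over any compact subset of $\Umc$, the following holds for small $h$. Every point of $\mathcal R_h$ is within $O(h^\infty)$ of a Bohr--Sommerfeld point, and every Bohr--Sommerfeld point is within $O(h^\infty)$ of exactly one point of $\mathcal R_h$.
\end{prop}

\begin{proof}
The first statement follows from Lemma \ref{lem:quasimode}(2). For the second, let $p$ be a Bohr--Sommerfeld point, and let $\beta$ be the quasimode of Lemma \ref{lem:quasimode}(3). There is an $M>0$, independent of $p$, such that for small $h$,
\begin{equation}\label{eqn:gap}
\|Pb\|\geq h^M\|b\|\quad\text{for all }b\perp\beta.
\end{equation}
Indeed, otherwise there would be a sequence of quasimodes orthogonal to $\beta$, contradicting Lemma \ref{lem:quasimode}(1).

Define $\mathcal L:\beta^\perp\times B\to L^2(E_{+-})$ by $\mathcal L(b,v):=Pb+A(v)\beta$. By Lemma \ref{lem:normal},
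\[\langle Pb,A(v)\beta\rangle=\langle A(v)^*b,P^*\beta\rangle=O(h^\infty)\,\|b\|\,|v|.\]
Together with \eqref{eqn:gap} and Lemma \ref{lem:quasimode}(3), this gives $\|\mathcal L(b,v)\|\geq ch^M(\|b\|+|v|)$. By \eqref{eqn:index}, the index of $\mathcal L$ is $(1-N)-1+N=0$. So $\mathcal L$ is invertible, and $\|\mathcal L^{-1}\|=O(h^{-M})$.

The equation $P(p+v,h)(\beta+b)=0$ is equivalent to
\[(b,v)=-\mathcal L^{-1}\big(P\beta+A(v)b\big).\]
The right side is a contraction of the ball of radius $h^{M+1}$, and its unique fixed point is $O(h^\infty)$. This gives a point $p+v\in\mathcal R_h$.

Conversely, let $p+v\in\mathcal R_h$ with $|v|\leq h^{2M+2}$, and let $\beta'$ be a unit vector in the kernel of $P(p+v,h)$. Then $\|P\beta'\|=O(h^{2M+2})$. By \eqref{eqn:gap}, a multiple of $\beta'$ has the form $\beta+b$ with $b\perp\beta$ and $\|b\|=O(h^{M+2})$. So $(b,v)$ is the fixed point.
\end{proof}

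Thus each point of $\mathcal R_h$ over a compact subset of $\Umc$ has a label $\mathbf m$. For $\mathbf m_0\in(\Z/2)^{2N}$ and $\varphi\in C_c(\Umc)$, a Riemann sum gives
\begin{equation}\label{eqn:Riemann}
\lim_{h\to0}h^{2N}\sum_{\substack{p\in\mathcal R_h\\ \mathbf m\equiv\mathbf m_0\bmod2}}\varphi(p)=(2\pi)^{-2N}\int\varphi\,d\widehat\nu.
\end{equation}

\subsection{Opers near the discriminant}
For a compact set $\Kmc\subset B$, let
\[W(\Kmc):=\bigcup_{p\in\Kmc}(\Sigma_p)^N\subset(T^*X)^N.\]
This is a compact set, whose symplectic volume controls the number of self-conjugate opers.

\begin{prop}\label{prop:upper}
For every compact set $\Kmc\subset B$,
\[\limsup_{h\to0}h^{2N}\,\#(\mathcal R_h\cap\Kmc)\leq(2\pi)^{-2N}\operatorname{vol}W(\Kmc).\]
The right side tends to zero as $\Kmc$ decreases to a compact subset of $\Dmc$.
\end{prop}

\begin{proof}
For $p\in\mathcal R_h$, let $\beta_p$ span the kernel of $P:=P(p,h)$, and set
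\[H_p:=\{A\beta_p:A\in\Amc\}\subset L^2(E_{+-}).\]
By \eqref{eqn:injective}, $\dim H_p=N$. Let $\Psi_p$ be a unit vector spanning $\bigwedge^NH_p$, viewed as an $L^2$ section of a line bundle over $X^N$.

We claim that the $\Psi_p$ are pairwise orthogonal. Let $p'\neq p$ lie in $\mathcal R_h$, and set $P':=P(p',h)$. Then $P'\beta_p=(P'-P)\beta_p$ is a non-zero vector in $H_p$. By Lemma \ref{lem:normal}, for all $A\in\Amc$,
\[\langle P'\beta_p,A\beta_{p'}\rangle=\langle A^*\beta_p,P'^*\beta_{p'}\rangle=0.\]
So the matrix of inner products between bases of $H_p$ and $H_{p'}$ is singular. Its determinant is a non-zero multiple of $\langle\Psi_p,\Psi_{p'}\rangle$, which proves the claim.

Every element of $H_p$ is annihilated by $P^*$, because $P^*A\beta_p=AP^*\beta_p=0$. By ellipticity, the unit vectors of $H_p$ are microlocalized on $\Sigma_p$, uniformly for $p\in\Kmc$. So $\Psi_p$ is uniformly microlocalized on $W(\Kmc)$. Let $a\in C_c^\infty(T^*X^N)$ be equal to $1$ near $W(\Kmc)$, and let $\widehat a$ be a quantization of $a$. Then $\widehat a\Psi_p=\Psi_p+O(h^\infty)$, so
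\[(1-o(1))\,\#(\mathcal R_h\cap\Kmc)\leq\sum_p\|\widehat a\Psi_p\|^2\leq\|\widehat a\|_{\mathrm{HS}}^2=(2\pi h)^{-2N}\Big(\int|a|^2+o(1)\Big).\]
Taking the infimum over $a$ proves the inequality.

If $\Kmc$ decreases to $\Kmc_0\subset\Dmc$, then $W(\Kmc)$ decreases to $W(\Kmc_0)$. This set lies in the holomorphic image of a variety of complex dimension at most $(N-1)+N$. Since $(T^*X)^N$ has complex dimension $2N$, it has volume zero.
\end{proof}

\section{Counting Hitchin opers}\label{sec:Hitchin}

It remains to decide which points of $\mathcal R_h$ have projectively Hitchin monodromy. We keep the notation of Section \ref{sec:regular}. By Theorem \ref{thm:positive}, each $p\in\mathcal R_h$ has monodromy in $\GL(V)$, so Section \ref{sec:Higgs} applies to its Higgs bundle $(E,\phi)$.

\begin{prop}\label{prop:parity}
Over any compact subset of $\Umc$, the following holds for small $h$. If $p\in\mathcal R_h$ has label $\mathbf m=(m_1,\dots,m_{2N})$, then the spectral curve of $-2h\phi$ is smooth and close to $\Sigma_p$, and the sign vector of $(E,\phi)$ is $((-1)^{m_1},\dots,(-1)^{m_{2N}})$.
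\end{prop}

\begin{proof}
It suffices to consider a sequence with $h\to0$ and $p\to p_\infty\in\Umc$. Let $q'\in B$ be the characteristic polynomial of $-2\phi$, and let $t$ be the largest of $1/h$ and the numbers $|q'_k|^{1/k}$. After passing to a subsequence, both $(th)^{-1}\cdot p$ and $t^{-1}\cdot q'$ converge. By Propositions \ref{prop:opertype}(1), \ref{prop:harmonictype}(1) and \ref{prop:compare}(1), their limits agree. If $th\to\infty$, then the first limit would be zero and the second would not. So $th$ is bounded, and it follows that $h\cdot q'\to p_\infty$. This proves the first statement.

Now take $t=1/h$. By part (2) of the same three propositions,
\[\exp\big(ih^{-1}\im\Pi_{c_i}(p,h)\big)-\epsilon(c_i)\to0.\]
The first term is $(-1)^{m_i}+O(h^\infty)$ by Proposition \ref{prop:BS}. So $\epsilon(c_i)=(-1)^{m_i}$ for small $h$.
\end{proof}

\begin{thm}\label{thm:count}
The measure $\nu$ is finite on compact sets, and for every $\varphi\in C_c(B_0)$,
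\begin{align*}
\lim_{h\to0}h^{2d}\sum_{P_q\text{ real}}\varphi(h\cdot q)&=\pi^{-2d}\int\varphi\,d\nu,\\
\lim_{h\to0}h^{2d}\sum_{P_q\text{ Hitchin}}\varphi(h\cdot q)&=(2\pi)^{-2d}\int\varphi\,d\nu.
\end{align*}
In particular, Theorem \ref{thm:C} holds.
\end{thm}

\begin{proof}
Summing \eqref{eqn:Riemann} over all $\mathbf m_0$ shows that on $B\setminus\Dmc$,
\begin{equation}\label{eqn:GL}
h^{2N}\sum_{p\in\mathcal R_h}\delta_p\longrightarrow\pi^{-2N}\,\widehat\nu.
\end{equation}
By Proposition \ref{prop:upper}, these measures are locally bounded on $B$ and leave no mass on $\Dmc$ in the limit. So $\widehat\nu$ is finite on compact sets, and \eqref{eqn:GL} holds on all of $B$. By Proposition \ref{prop:parity} and Section \ref{sec:Higgs}, the points with projectively Hitchin monodromy make up exactly $2^{2g}$ of the $2^{2N}$ classes $\mathbf m_0$. So the limit for these points is $2^{2g-2N}=2^{-2d}$ times the right side of \eqref{eqn:GL}.

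Finally, we pass from linear opers to opers. The twist $(P_q)^\eta$, with $q\in B_0$, is a multiple of $P(p,h)$ for some $p\in B$. Under the identification used in \eqref{eqn:product}, we have $p=(h\cdot q,h\eta)+O(h)$ on bounded sets. Apply \eqref{eqn:GL} to the function $\varphi\times\varphi_1$, where $\varphi_1\in C_c(H^0(X,K))$ is non-negative and $\int\varphi_1\,d\nu_1=1$. By Lemma \ref{lem:twist}, only the real opers $P_q$ contribute, and for each of them $\eta$ runs over a coset of a fixed lattice of covolume $\pi^{2g}$. Uniformly in the coset,
\[h^{2g}\sum_\eta\varphi_1(h\eta)\to\pi^{-2g}.\]
Since $N=d+g$, the first formula now follows from \eqref{eqn:product}. Twisting does not change the projectivized monodromy, so the second formula follows in the same way.
\end{proof}

\begin{cor}\label{cor:dense}
Let $n\geq3$, and let $\Omega$ be as in Theorem \ref{thm:C} with $\nu(\Omega)>0$. Among the Hitchin opers $P_q$ with $q\in t\cdot\Omega$, the proportion with Zariski dense holonomy tends to $1$ as $t\to\infty$.
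\end{cor}

\begin{proof}
By Guichard's classification of Zariski closures (see \cite{Sam}), a Hitchin representation that is not Zariski dense is conjugate to its contragredient. Since $\hol$ is injective on $\Op(X)$, an oper $P_q$ with such a holonomy satisfies $P_q^T=(-1)^nP_q$. Comparing the coefficients of $\partial_z^{n-3}$ gives $q_3=O(t^2)$. So the points $t^{-1}\cdot q$ accumulate only on the $\nu$-null set $\{p_3=0\}$. By Theorem \ref{thm:count}, there are $o(t^{2d})$ of them.
\end{proof}

\end{document}
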